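\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[The cubic NLS at critical regularity]
{Global well-posedness and scattering for the defocusing cubic Schr\"odinger equation in $H^{1/2}(\R^3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55}
\keywords{Nonlinear Schr\"odinger equation, critical regularity, scattering}

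\begin{abstract}
We show that the equation $iu_t+\Delta u=|u|^2u$ on $\R^3$ is globally wellposed in the scaling-critical space $\dot H^{1/2}$, and that solutions with data in $H^s$ scatter for every $s\ge\frac12$. No symmetry, smallness, or \emph{a priori} bound is assumed, and the range of $s$ is optimal. The best earlier result, due to Su and Zhao, requires $s>\frac12$. The main step is to prove that the energy below frequency $N$ is almost conserved for a time exponentially long in $N$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{equation}
\begin{cases}
iu_t+\Delta u=F(u):=|u|^2u,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
for $u:\R\times\R^3\to\mathbb C$. Smooth solutions conserve the mass $\|u(t)\|_2^2$ and the energy
\[
E(u):=\int_{\R^3}\bigl[\tfrac12|\nabla u|^2+\tfrac14|u|^4\bigr]\,dx .
\]
The rescaling
\begin{equation}\label{scaling}
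u^\lambda(t,x):=\lambda^{-1}u(\lambda^{-2}t,\lambda^{-1}x)
\end{equation}
preserves both the equation and the $\dot H^{1/2}$-norm. The problem is locally wellposed in $\dot H^{1/2}$ and in $H^s$ for $s\ge\frac12$, \cite{cw}, and illposed for $s<\frac12$, \cite{cct}. In $H^1$, solutions are global and scatter, \cite{gv}.

For $\frac12\le s<1$ the energy may be infinite. Bourgain, \cite{bourgain}, proved global well-posedness for $s>\frac{11}{13}$. Colliander, Keel, Staffilani, Takaoka, and Tao, \cite{ckstt}, obtained scattering for $s>\frac45$ by combining an almost conservation law (the $I$-method) with their interaction Morawetz inequality
\begin{equation}\label{morawetz}
\|u\|_{L^4_{t,x}(I\times\R^3)}^4\lesssim\|u_0\|_2^2\,\|u\|^2_{L^\infty_t\dot H^{1/2}_x(I\times\R^3)} .
\end{equation}
Visan and Zhang, \cite{vz}, extended this strategy to $|u|^pu$ on $\R^n$, for $n\ge3$ and $\frac4n<p<\frac4{n-2}$. They proved scattering for $s>s_0(n,p)$, where $s_0(3,2)\approx0.895$; their thresholds were recently lowered by Ma, Miao, Song, and Zheng, \cite{mmsz}. For \eqref{equation} itself, Dodson, \cite{dodson13}, reached $s>\frac57$ and Su, \cite{su}, reached $s>\frac{49}{74}$. The whole subcritical range $s>\frac12$ was obtained by Dodson, \cite{dodson19}, for radial data, and by Su and Zhao, \cite{sz}, in general. See \cite{wang} for a two-dimensional counterpart.

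At $s=\frac12$, Kenig and Merle, \cite{km}, showed that a solution is global and scatters \emph{if} it stays bounded in $\dot H^{1/2}$. The unconditional large-data results of \cite{dodson20, dodson21, sw} require the data to lie in smaller spaces. We prove the endpoint theorem without such hypotheses.

\begin{theorem}\label{main}
The problem \eqref{equation} is globally wellposed in $\dot H^{1/2}(\R^3)$. If $s\ge\frac12$ and $u_0\in H^s(\R^3)$, then the solution belongs to $L^\infty_tH^s_x\cap L^8_tL^4_x(\R\times\R^3)$, and there are unique $u_\pm\in H^s$ with
\[
\|u(t)-e^{it\Delta}u_\pm\|_{H^s}\to0\quad\text{as}\quad t\to\pm\infty .
\]
\end{theorem}

The table lists the ranges in which scattering for general data in $H^s(\R^3)$ has been proved.
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
\cite{vz}&\cite{ckstt}&\cite{dodson13}&\cite{su}&\cite{sz}&Theorem~\ref{main}\\ \hline
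$s>s_0(3,2)$&$s>\frac45$&$s>\frac57$&$s>\frac{49}{74}$&$s>\frac12$&$s\ge\frac12$\\ \hline
\end{tabular}
\end{center}

\begin{remarks} \ \\
1. Scattering is conjectured for all data in $\dot H^{1/2}$. For data of infinite mass we prove only global well-posedness. At $s=\frac12$ our bounds depend on the profile of $u_0$, and not just on its norm.

\noindent
2. The proof needs a polynomial nonlinearity. Equation \eqref{equation} is the only such case in the range of \cite{vz}, and we claim nothing for the other pairs $(n,p)$.
\end{remarks}

Here is the idea. Let $c(M)$ be the $\dot H^{1/2}$-size of $u_0$ near the dyadic frequency $M$. Since $\sum_Mc(M)^2<\infty$, we have $c(M)^2\log M\to0$ along a sequence. If we rescale so that such an $M$ becomes $N\sim\log M$, then the energy below frequency $N$ is small. However, unit time has become exponentially long in $N$, so we need almost conservation on that time scale.

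As in \cite{dodson19, sz}, we estimate high frequencies on the whole time interval at once. As in \cite{sz}, we do so through $L^2_{t,x}$ bounds for products, and we control low frequencies by their energy and not their mass. Induction on dyadic frequencies, as used in those papers, gives a superpolynomial gain, but not an exponential one. Two further ingredients close this gap. The first is a weighted Strichartz estimate at frequency $K$ that holds without loss up to time $e^{CK}$. The second is a splitting of the solution into an analytic part and a radiative part whose spacetime norms do not grow with time. It is motivated by Tao's decomposition of radial solutions into radiation and a smooth weakly bound state, \cite{tao}. We obtain analyticity by working with frequencies in \emph{time}: three waves with time frequencies $\pm k_i^2$ produce time frequency at most $k_1^2+k_2^2+k_3^2$. This leaves just enough room to use the partial gains supplied by the estimates of Du and Zhang, \cite{dz}, and of Lee, Rogers, and Vargas, \cite{lrv}.

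Section~2 contains notation and the linear estimates. Theorem~\ref{main} is proved in Section~3.

\section{Preliminaries}

We fix $\beta:=10^{-4}$, a number $\delta>0$ that is sufficiently small compared with $\beta$, and $\gamma:=\frac14-\delta$. Constants implicit in $\lesssim$ may depend on $\delta$ and on fixed cutoffs, while those in exponents $O(\delta)$ are absolute. We write $L^q_tL^r_x(I)$ and $L^r_xL^q_t(I)$ for mixed norms on $I\times\R^3$, omitting $I$ when $I=\R$. We set $S:=L^\infty_tL^2_x\cap L^{8/3}_tL^4_x$. Fourier variables are normalized so that $i\partial_t+\Delta$ has symbol $\tau-|\xi|^2$.

Let $0\le\varphi\le1$ be smooth and even, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. For $K\in\{1,2,4,\dots\}$, let $P_{\le K}$ have symbol $\varphi(|\xi|/K)$. Put $P_{>K}:=1-P_{\le K}$, $P_1:=P_{\le1}$, and $P_K:=P_{\le K}-P_{\le K/2}$ for $K\ge2$.

We use the Bernstein, dispersive, and Strichartz inequalities freely, together with the standard local theory (see \cite{cw, km}). Each $u_0\in\dot H^{1/2}$ has a unique maximal solution. On compact subintervals of its lifespan it lies in $C_t\dot H^{1/2}_x\cap L^8_tL^4_x$ and depends continuously on $u_0$. It can be continued as long as its $L^8_tL^4_x$-norm is finite. Regularity and continuous dependence persist in $H^s$, $s\ge\frac12$, because
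\begin{equation}\label{leibniz}
\|\la\nabla\ra^sF(u)\|_{L^{8/5}_tL^{4/3}_x}\lesssim\|u\|_{L^8_tL^4_x}^2\|\la\nabla\ra^su\|_S .
\end{equation}
Data in $H^\infty$ give global solutions, which we call smooth.

We quote two deeper estimates.

\begin{lemma}[\cite{dz, lrv}]\label{quoted}
Let $\hat f$ be supported where $|\xi|\sim K\ge1$, and let $K^2|I|\gtrsim1$. Let $q=3+4\delta$ and $\frac1r=\frac12-\frac1q$. Then
\begin{align}
\|e^{it\Delta}f\|_{L^2_xL^\infty_t(I)}&\lesssim(K^2|I|)^{\frac38+\delta}\|f\|_2,\label{DZ}\\
\|e^{it\Delta}f\|_{L^q_xL^r_t}&\lesssim K\|f\|_2 .\label{LRV}
\end{align}
\end{lemma}

Indeed, by scaling we may take $K=1$. Then \eqref{DZ} is the maximal estimate of \cite{dz} on balls of radius $|I|$, summed over such balls; this is possible because the waves travel at bounded speed. In \cite{lrv} the bound $L^2\to L^q_xL^{r_0}_t$ is proved for $q>3$, $2\le r_0<\infty$, and $\frac4q+\frac1{r_0}=\frac32$. Since $r_0<r$, Bernstein's inequality in $t$ gives \eqref{LRV}.

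We will treat two of the factors in $F(u)$ as weights. For an interval $J$, write $a_J^*(x):=\|a(\cdot,x)\|_{L^\infty(J)}$.

\begin{definition}
Let
\[
\|a\|_{\cA}:=\|a\|_{L^\infty_tL^4_x}+\sup_{|J|\ge1}\ \inf\bigl\{\|f\|_4+|J|^{-1/2}\|h\|_2:\ a_J^*\le f+h\bigr\},
\]
and let $\cB$ be the sum space $\cA+(L^8_tL^4_x\cap L^\infty_tL^2_x)$. Set
\[
\|w\|_{X(I)}:=\sup_{\|a\|_\cA\le1}\|aw\|_{L^2_{t,x}(I)},\qquad
\|w\|_{\cX(I)}:=\sup_{\|a\|_\cB\le1}\|aw\|_{L^2_{t,x}(I)},
\]
and $\|G\|_{\cX'(I)}:=\sup\{\|Gw\|_{L^1_{t,x}(I)}:\|w\|_{\cX(I)}\le1\}$.
\end{definition}

These norms are monotone in the modulus of the function and compatible with translations. By Minkowski's inequality, convolution with an integrable kernel is therefore harmless, which we often use without comment. Clearly $\|w\|_X\le\|w\|_{L^2_tL^4_x}$, and
\begin{equation}\label{holder}
\|w\|_\cX\le\|w\|_{L^2_tL^4_x}+\|w\|_{L^{8/3}_tL^4_x},\qquad
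\|a_1a_2w\|_{\cX'}\le\|a_1\|_\cB\|a_2\|_\cB\|w\|_\cX .
\end{equation}
If $\|a\|_\cA\le1$, $|J|\ge1$, and $\mu>0$, the definition gives
\begin{equation}\label{levels}
\|a_J^*1_{a_J^*>\mu}\|_2\lesssim|J|^{1/2}+\mu^{-1},\qquad
\|a_J^*1_{a_J^*\le|J|^{-1/2}}\|_4\lesssim1 .
\end{equation}

The next lemma shows that solutions of finite energy belong to $\cA$, whatever their mass.

\begin{lemma}\label{maximal}
Let $v\in C^1_tH^\infty_x(J)$ and $G=(i\partial_t+\Delta)v$. Then
\[
\int\min\bigl\{(v_J^*)^4,|J|^{-1}(v_J^*)^2\bigr\}\,dx\lesssim\frac1{|J|}\int_J\int\bigl[|\nabla v|^2+|v|^4+|G|^{4/3}\bigr]\,dx\,dt .
\]
\end{lemma}

\begin{proof}
By \eqref{scaling} we may take $J=[0,1]$. We first show that
\begin{equation}\label{three}
v_J^*\le\cS_1v+\cS_2v+\cS_3G .
\end{equation}
Here $\cS_1$ and $\cS_3$ are sublinear and bounded from $L^p_{t,x}(J)$ to $L^p_x$ for $\frac54\le p\le\infty$, while
\[
\|\cS_2v\|_2\lesssim\|\omega(|\nabla|)v\|_{L^2_{t,x}(J)},\qquad\omega(\rho):=\min\{\rho^2,\rho^{1-\frac1{400}}\}.
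\]
The piece $P_1v$ is bounded by $\int_J(|P_1v|+|\Delta P_1v|+|P_1G|)\,dt$, which has this form. For $K\ge2$, let $\Lambda=K^{1/20}$ and split $J$ into intervals $I$ of length $\sim\Lambda K^{-2}$. Averaging Duhamel's formula over its base point gives, for $t\in I$,
\[
|P_Kv(t)|\le\frac1{|I|}\int_I|e^{i(t-s)\Delta}P_Kv(s)|\,ds+\int_I|e^{i(t-s)\Delta}P_KG(s)|\,ds .
\]
Take the supremum over $t$ and $I$. By \eqref{DZ} and square summation in $I$, the first term has $L^2_x$-norm
\[
\lesssim\Lambda^{2/5}|I|^{-1/2}\|P_Kv\|_{L^2_{t,x}(J)}\sim K^{1-\frac1{200}}\|P_Kv\|_{L^2_{t,x}(J)}.
\]
In the second term the kernel is $O(K^3\la Kx/\Lambda\ra^{-4})$ uniformly in $t,s$. Its $L^p_x$-norm is thus $\lesssim\Lambda^3|I|^{1-1/p}\|G\|_p\lesssim K^{-1/5}\|G\|_p$. Summing in $K$ proves \eqref{three}.

The region $v_J^*\le3$ is now controlled by $\|\cS_1v\|_4^4+\|\cS_2v\|_2^2+\|\cS_3G\|_{4/3}^{4/3}$, which is acceptable. Next, by the $L^\infty$ bounds, the parts of $v$ and $G$ of modulus less than a small constant $c$ contribute at most $1$ to \eqref{three}. So Chebyshev's inequality gives the case $\lambda=1$ of
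\[
\lambda^2|\{v_J^*>3\lambda\}|\lesssim\int_J\!\int\Bigl[\lambda^2|v|^21_{|v|>c\lambda}+\lambda^2\bigl|\omega\bigl(\tfrac{|\nabla|}\lambda\bigr)v\bigr|^2+\lambda^{\frac14}|G|^{\frac54}1_{|G|>c\lambda^3}\Bigr].
\]
For dyadic $\lambda>1$, split $J$ into $\lambda^2$ equal intervals, apply that case to $v^\lambda$ on each, and add. Summing over dyadic $\lambda\ge1$ proves the lemma.
\end{proof}

For the rest of this section, $K\ge1$ and $P$ is a multiplier with symbol $p(|\xi|/K)$, where $p\in C_c^\infty(0,\infty)$ is real and fixed. For dyadic $D$ define
\begin{equation}\label{gamma}
\Gamma_{\le D}G(t):=-i\int_0^\infty\varphi(\sigma/D)e^{i\sigma\Delta}PG(t-\sigma)\,d\sigma,\qquad\Gamma_D:=\Gamma_{\le D}-\Gamma_{\le D/2}.
\end{equation}

\begin{lemma}\label{kernel}
For fixed $\psi\in C_c^\infty(0,\infty)$ and $D\ge1$,
\[
\Bigl\|\int\psi(\sigma/D)e^{i\sigma\Delta}PG(t-\sigma)\,d\sigma\Bigr\|_{L^\infty_xL^2_t}\lesssim(KD)^{-1}\|G\|_{L^1_xL^2_t}.
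\]
\end{lemma}

\begin{proof}
By Minkowski and Plancherel in $t$, it suffices to show that the Fourier transform in time of the kernel is $O((KD)^{-1})$. If $|x|\ll KD$, nonstationary phase bounds the kernel by $K^3(K^2D)^{-2}$, and we integrate in time. Otherwise we use polar coordinates. The transform is a constant multiple of
\[
\int_0^\infty D\hat\psi\bigl(D(\tau-\rho^2)\bigr)p(\rho/K)\frac{\sin\rho|x|}{|x|}\,\rho\,d\rho=O(|x|^{-1}).\qedhere
\]
\end{proof}

In the next two lemmas $C_0$ is any fixed constant.

\begin{lemma}[Weighted Strichartz estimate]\label{weighted}
Let $J=[t_0,t_1]$ with $|J|\le e^{C_0K}$. Then
\begin{equation}\label{w1}
\Bigl\|e^{it\Delta}Pf+\int_{t_0}^te^{i(t-s)\Delta}PG(s)\,ds\Bigr\|_{S(J)\cap\cX(J)}\lesssim\|f\|_2+\|G\|_{\cX'(J)} .
\end{equation}
Moreover, on the whole time axis,
\begin{align}
\|\Gamma_{\le D}G\|_\cX&\lesssim\|G\|_{\cX'}&&\text{if }1\le D\le e^{C_0K},\label{w2}\\
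\|ae^{it\Delta}Pf\|_{L^2_{t,x}}&\lesssim\|f\|_2&&\text{if }\|a\|_\cA\le1,\ \|a\|_{L^\infty_tL^2_x}\le e^{C_0K}.\label{w3}
\end{align}
\end{lemma}

\begin{proof}
Let $a\ge0$ and $\|a\|_\cA\le1$. Let $H<\infty$ be the norm of $f\mapsto ae^{it\Delta}Pf$ from $L^2$ to $L^2_{t,x}(J)$. For unit vectors $g,h\in L^2_{t,x}(J)$ we claim that
\begin{equation}\label{form}
\Bigl|\iint_{s<t}\bigl\la e^{i(t-s)\Delta}P^2(ag)(s),(ah)(t)\bigr\ra\,ds\,dt\Bigr|\lesssim1+H .
\end{equation}
As in \cite{kt}, we decompose both in $t-s$ and in amplitude. Take a Whitney decomposition of $\{s<t\}$ into dyadic squares of side $D\le|J|$, on which $D\le t-s\le4D$. The squares with $D<1$ contribute $O(1)$ in total, because $\|e^{it\Delta}\|_{L^{4/3}\to L^4}\lesssim|t|^{-3/4}$.

For $D\ge1$, let $\mu_D$ be the largest power of two not exceeding $D^{-1/2}$. Write $g=g^D+\sum_{\mu\le\mu_D}g_\mu$, where $\mu$ is dyadic, $g^D=g1_{a>\mu_D}$, and $g_\mu=g1_{\mu/2<a\le\mu}$. If $I\subset J$ has length $O(D)$ and $\|\cdot\|$ denotes the $L^2_{t,x}(I)$-norm, then by \eqref{levels}
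\begin{equation}\label{pieces}
\begin{aligned}
\Bigl\|\int_Ie^{-is\Delta}P(ag^D)\,ds\Bigr\|_2&\le H\|g^D\|,&\|ag^D\|_{L^1_xL^2_t(I)}&\lesssim D^{\frac12}\|g^D\|,\\
\Bigl\|\int_Ie^{-is\Delta}P(ag_\mu)\,ds\Bigr\|_2&\lesssim\mu D^{\frac12}\|g_\mu\|,&\|ag_\mu\|_{L^1_xL^2_t(I)}&\lesssim\mu^{-1}\|g_\mu\| .
\end{aligned}
\end{equation}
Split $h$ in the same way. On each square we may use either Cauchy--Schwarz with the left column, or Lemma~\ref{kernel} with the right column. Squares of equal size are summed by Cauchy--Schwarz.

The pair $(g^D,h^D)$ contributes $O(K^{-1})$ for each $D$, and there are $O(K)$ values of $D$. The pairs $(g_\mu,h_{\mu'})$ contribute
\[
\lesssim\sum_{\mu,\mu'}\ \sum_{D\le\max(\mu,\mu')^{-2}}\mu\mu'D\|g_\mu\|_2\|h_{\mu'}\|_2\lesssim1
\]
by Schur's test. The pairs $(g_\mu,h^D)$ contribute at most a constant times
\[
(1+H)\sum_{\mu\le1}\|g_\mu\|_2\sum_{D\le|J|}\min\Bigl\{\mu D^{\frac12},\frac1{K\mu D^{1/2}}\Bigr\}.
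\]
The inner sum is $O(\min\{K^{-1/2},\mu|J|^{1/2}\})$, and its squares sum over $\mu\le1$ to $O(K^{-1}\log(2+K|J|))=O(1)$. The pairs $(g^D,h_\mu)$ are symmetric. This proves \eqref{form}.

By $TT^*$ we get $H^2\lesssim1+H$, so $H\lesssim1$ and \eqref{form} is $O(1)$. Two different weights $a,a'\in\cA$ are handled by using $|a|+|a'|$. We may replace $P^2$ by $P$, by writing $P=P\tilde P^2$ with a wider cutoff $\tilde P$. If one or both weights are in $L^8_tL^4_x$ instead, the same bounds follow from H\"older, Strichartz, and the Christ--Kiselev lemma \cite{ck}, since $\frac85<2<\frac83$. Duality now gives \eqref{w1}.

For \eqref{w2}, expand $\varphi((t-s)/D)$ as a Fourier integral. The bounds just proved then control $g\mapsto a\Gamma_{\le D}(a'g)$ on intervals of length $O(D)$. We square sum over these intervals and use duality. For \eqref{w3}, use $TT^*$ and apply \eqref{w2} with $D\sim e^{4C_0K}$. The remaining operator has norm $\lesssim\|a\|_{L^\infty_tL^2_x}^2\int_D^\infty\sigma^{-3/2}\,d\sigma\lesssim1$.
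\end{proof}

Finally, we record the gains enjoyed by a wave emitted long ago. For $|I|\ge1$ set
\begin{align*}
[w]_I:={}&\sup_{I'\subset I,\ |I'|\ge1}(|I|/|I'|)^{\frac14}\|w\|_{X(I')}\\
&+K^{-2}\Bigl(\|w\|_{L^\infty_tL^2_x(I)}+|I|^{\frac18-\delta}\|w\|_{L^4_{t,x}(I)}+|I|^{-\frac38-\delta}\|w\|_{L^2_xL^\infty_t(I)}\Bigr).
\end{align*}

\begin{lemma}\label{dispersed}
Let $1\le|I|\le e^{C_0K}$.

\noindent{\rm(i)} Suppose that on $I\times\R^3$ the function $|w|$ is bounded by an average of functions $|e^{it\Delta}f|$, where $f$ has frequency $\sim K$ and $\|f\|_2\le\alpha$. Suppose also that $\|w\|_{L^\infty_xL^2_t(I)}\le\ell$. Then
\[
[w]_I\lesssim K^{-1/2}\alpha+|I|^{1/4}(\alpha\ell)^{1/2}.
\]
{\rm(ii)} If $|I|=D/8$, then $[\Gamma_D(ag)]_I\lesssim\|a\|_\cA\|g\|_{L^2_{t,x}(I^*)}$, where $I^*$ is the $2D$-neighborhood of $I$.
\end{lemma}

\begin{proof}
(i) Splitting a weight at height $\mu$ and using \eqref{levels}, we get
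\[
\|w\|_{X(I')}\lesssim\mu|I'|^{1/2}\alpha+(|I'|^{1/2}+\mu^{-1})\ell .
\]
Optimizing in $\mu$ gives $|I'|^{1/4}(\alpha\ell)^{1/2}+|I'|^{1/2}\ell$. By \eqref{w1} we also have $\|w\|_{X(I')}\lesssim\alpha$. The smaller of these two bounds is $O(|I'|^{1/4}(\alpha\ell)^{1/2})$. By H\"older and \eqref{LRV},
\[
\|w\|_{L^4_{t,x}(I)}\le\|w\|_{L^q_xL^r_t(I)}^{\frac34+\delta}\,\ell^{\frac14-\delta}\lesssim K\alpha^{\frac12+2\delta}(\alpha\ell)^{\frac14-\delta}.
\]
The other two norms are bounded using unitarity and \eqref{DZ}.

(ii) Assume $a\ge0$ and $\|a\|_\cA=1$. Split $g$ as in \eqref{pieces}, but merge all $g_\mu$ with $\mu\le(KD)^{-2}$. This gives $O(K)$ disjointly supported pieces $g_i$. Let $G_i$ be their norms on $I^*$. Expanding the cutoff in $\Gamma_D$ as a Fourier integral shows that (i) applies to $\Gamma_D(ag_i)$. By \eqref{pieces} and Lemma~\ref{kernel}, we may take $\alpha\lesssim G_i$ and $\alpha\ell\lesssim K^{-1}D^{-1/2}G_i^2$. For the merged piece these bounds follow instead from $\alpha\lesssim K^{-2}D^{-3/2}G_i$ and $\ell\lesssim K^{3/2}D^{1/2}\alpha$. Hence $[\Gamma_D(ag_i)]_I\lesssim K^{-1/2}G_i$, and we sum by Cauchy--Schwarz.
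\end{proof}

\section{Proof of Theorem~\ref{main}}

\subsection{Global well-posedness}

We call a positive sequence $(m_K)_{K\ge1}$, indexed by dyadic $K$, an \emph{envelope} if $\frac14m_K\le m_{2K}\le2^{-1/4}m_K$. Then $m_K\ge m_1K^{-2}$ and $\sum_{K'\ge K}m_{K'}\lesssim m_K$. The theorem rests on the following almost conservation law, whose proof occupies Sections~\ref{s:energy} and~\ref{s:split}.

\begin{proposition}\label{almost}
There are constants $\eps,c_0>0$ with the following property. Let $N\ge\eps^{-1}$ be dyadic, and let $m$ be an envelope with
\begin{equation}\label{envelope}
\eps\le m_1\le3\eps,\qquad m_K\ge\frac{\eps^2}K\ \text{ for all }K,\qquad m_N\le\frac{3\eps^2}N,\qquad\sum_{K\ge N}Km_K^2\le\eps^2 .
\end{equation}
Let $u$ be a smooth solution with $E(P_{\le N}u_0)\le\eps^5$ and $\|P_Ku_0\|_2\le\eps m_K$ for $K\ge N$. Then, on $J_0=[0,e^{c_0N}]$,
\begin{equation}\label{boot}
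\sup_{t\in J_0}E(P_{\le N}u(t))\le\eps^4\qquad\text{and}\qquad\|P_Ku\|_{S(J_0)}\le m_K\quad\text{for }K\ge N.
\end{equation}
\end{proposition}

By Bernstein and the Littlewood--Paley inequality, \eqref{envelope} and \eqref{boot} imply
\begin{equation}\label{tail}
\|P_{>N}u\|_{L^\infty_tH^{1/2}_x(J_0)}+\|P_{>N}u\|_{L^8_tL^4_x(J_0)}\lesssim\eps .
\end{equation}

Let $u_0\in\dot H^{1/2}$. By time reversal we need only consider $t\ge0$. For dyadic $M$ put
\[
c(M)^2:=\int\min\Bigl\{\frac{|\xi|}M,\frac M{|\xi|}\Bigr\}^{1/2}|\xi|\,|\hat u_0(\xi)|^2\,d\xi .
\]
Then $\sum_Mc(M)^2<\infty$, and $c(M)$ changes by a factor of at most $2^{1/4}$ when $M$ is doubled. Since the harmonic series diverges, there is a sequence of $M\to\infty$ along which $c(M)^2\log M\to0$.

For such $M$, let $N$ be the least dyadic number with $c_0N\ge100\log M$, and let $\lambda=M/N$. Thus $N,\lambda\to\infty$ and $Nc(M)^2\to0$. Using $\|f\|_4^2\lesssim\|f\|_{\dot H^{1/2}}\|\nabla f\|_2$, we find
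\begin{align*}
E(P_{\le N}u_0^\lambda)&\lesssim(1+\|u_0\|_{\dot H^{1/2}}^2)Nc(M)^2\to0,\\
\|P_Ku_0^\lambda\|_2&\le CK^{-1/2}c(\lambda K)\quad\text{for }K\ge2 .
\end{align*}
The sequence
\[
m_K:=\eps K^{-2}+\eps^2K^{-1}+C\eps^{-1}K^{-1/2}c(\lambda K)
\]
is an envelope, and it satisfies \eqref{envelope} once $M$ is large. So Proposition~\ref{almost} applies, with the same $N$ and $m$, to all the smooth data obtained by restricting the Fourier transform of $u_0^\lambda$ to annuli. By \eqref{boot} and \eqref{tail}, the corresponding solutions are uniformly bounded in $L^8_tL^4_x(J_0)$. By the local theory, $u^\lambda$ exists on $J_0$ and is their limit. Hence $u$ exists on $[0,M^{50}]$. As $M$ is arbitrarily large, $u$ is global.

\subsection{Scattering}

Now let $u_0\in H^s$ with $s\ge\frac12$, and allow constants to depend on $\|u_0\|_{H^{1/2}}$. We look for a long interval on which $u$ is small, as in the classical argument in the energy space, \cite{gv}. With $M$ as above, $\|u^\lambda\|_2^2\lesssim M$. Apply \eqref{boot}, \eqref{tail}, and \eqref{morawetz} to the smooth approximations and pass to the limit. On $J_0$ this gives
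\[
\|u^\lambda\|_{L^\infty_t\dot H^{1/2}_x}^2\lesssim M^{1/2},\qquad
\|u^\lambda\|_{L^8_tL^4_x}^8\lesssim1+\|P_{\le N}u^\lambda\|_{L^4_{t,x}}^4\lesssim M^{3/2}.
\]
The norms on the left are scale invariant, so $u$ obeys the same bounds on $[0,M^{50}]$. This interval therefore contains an interval $[t_0,t_1]$ of length $M^{25}$ on which $\|u\|_{L^8_tL^4_x}^8\lesssim M^{-23}$.

For $t\ge t_1$, the function
\[
h(t):=-i\int_0^{t_0}e^{i(t-t')\Delta}F(u(t'))\,dt'=e^{i(t-t_0)\Delta}u(t_0)-e^{it\Delta}u_0
\]
satisfies $\|h(t)\|_2\lesssim1$. Since $\dot H^{1/2}\subset L^3$, it also satisfies $\|h(t)\|_\infty\lesssim M(t-t_0)^{-1/2}$. Hence $\|h\|^8_{L^8_tL^4_x([t_1,\infty))}\lesssim M^{-21}$. As $t_1\ge M^{25}$, the same norm of $e^{it\Delta}u_0$ tends to zero with $M^{-1}$. For the rest of the Duhamel integral we use the $L^{4/3}\to L^4$ dispersive estimate and the Hardy--Littlewood--Sobolev inequality. Altogether, uniformly in $T>t_1$,
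\[
\|u\|_{L^8_tL^4_x([t_0,T])}\le o(1)+C\|u\|_{L^8_tL^4_x([t_0,T])}^3\quad\text{as }M\to\infty .
\]
For large $M$, a continuity argument gives $u\in L^8_tL^4_x([0,\infty))$.

Split $[0,\infty)$ into finitely many intervals on which this norm is small. Strichartz and \eqref{leibniz} show that $\la\nabla\ra^su\in S([0,\infty))$, and then that $e^{-it\Delta}u(t)$ is Cauchy in $H^s$ as $t\to\infty$. Its limit is $u_+$. This proves Theorem~\ref{main}, given Proposition~\ref{almost}.

\subsection{Proof of Proposition~\ref{almost}}\label{s:energy}

We need the following long-time estimate.

\begin{proposition}\label{longtime}
There are $\eta_0,c_1>0$ with the following property. Let $u$ be a smooth solution, $T\ge1$, and $\tilde u:=1_{[0,T]}(t)u$. Let $m$ be an envelope with $\eta:=m_1\le\eta_0$, and suppose that
\[
\|\tilde u\|_\cB\le\eta\qquad\text{and}\qquad\|P_K\tilde u\|_{L^\infty_tL^2_x}\le m_K\quad\text{for }K\ge2 .
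\]
Then $\|P_Ku\|_{\cX([0,T])}\lesssim m_K+\eta e^{-c_1K}T^{1/2}$ for all $K$.
\end{proposition}

Assume this for now, and set $c_0=c_1/128$. The constants below do not depend on $\eps$. It suffices to show that \eqref{boot} implies the same bounds with an extra factor $\frac12$. Indeed, we can then run a continuity argument over the data $\theta u_0$, $0\le\theta\le1$. The relevant quantities are continuous in $\theta$, because $m_K\ge\eps K^{-2}$ and the solution varies continuously in $C_tH^3_x(J_0)$.

So assume \eqref{boot}. All functions below are restricted to $J_0$. Put $v=P_{\le N}u$ and $w=P_{>N}u$. For $J\subset J_0$ with $|J|\ge1$, \eqref{boot} and \eqref{tail} give
\[
\|P_{\le N}F(u)\|_{L^{4/3}_{t,x}(J)}^{4/3}\lesssim\|u\|_{L^4_{t,x}(J)}^4\lesssim\eps^4|J| .
\]
Lemma~\ref{maximal} then yields $\|v\|_\cA\lesssim\eps$, and so $\|u\|_\cB\lesssim\eps$. For $2\le K<N$ the energy bound gives $\|P_Ku\|_2\lesssim\eps^2/K\le m_K$. Thus Proposition~\ref{longtime} applies with a constant multiple of $m$. For $K\ge N/128$ we have $\eps e^{-c_1K}|J_0|^{1/2}\le\eps e^{-c_1K/2}\lesssim m_K$. Hence
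\begin{equation}\label{Xbound}
\|P_{>K}u\|_\cX\lesssim m_K\quad\text{for }K\ge N/128 .
\end{equation}

Let $K\ge N$. Since $P_KF(u)=P_K[F(u)-F(P_{\le K/16}u)]$, the estimates \eqref{w1}, \eqref{holder}, and \eqref{Xbound} give
\[
\|P_Ku\|_S\lesssim\eps m_K+\eps^2m_K .
\]
For small $\eps$ this improves the second bound in \eqref{boot}.

We turn to the energy. Let $l=P_{\le N/128}u$ and $h=u-l$, so that $\|h\|_\cX+\|w\|_\cX\lesssim m_N$. Put
\[
R_1=F(v)-F(l),\qquad R_2=P_{\le N}[F(u)-F(l)],\qquad L=\Delta l-F(l).
\]
Since $P_{\le N}F(l)=F(l)$, the equation gives
\[
\frac d{dt}E(v)=\operatorname{Re}\la v_t,R_1-R_2\ra,\qquad-iv_t=\Delta P_{\le N}h-R_2+L .
\]
Every monomial in $R_1$ or $R_2$ contains $h$ or $P_{\le N}h$. Its other two factors are $O(\eps)$ both in $\cB$ and in $L^\infty_t(L^3_x+L^4_x)$. As $R_1$ and $R_2$ have frequency $O(N)$, \eqref{holder} and Bernstein give
\[
\|R_i\|_{\cX'}\lesssim\eps^2m_N,\qquad\|R_i\|_{L^2_{t,x}}\lesssim N\eps^2m_N .
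\]
So $\Delta P_{\le N}h$ and $R_2$ contribute $O(\eps^2N^2m_N^2)$ to the increment.

The function $L$ has frequency at most $3N/64$, and $\|L\|_\cB\lesssim N^2\eps$. In particular $\la L,R_1-R_2\ra=\la L,F(v)-F(v+w)\ra$. Expand this using $v=l+P_{\le N}h$. Every term contains $w$, which has frequency at least $N$, and so the terms with two factors $l$ vanish. Each remaining term has two factors that are $O(m_N)$ in $\cX$. By \eqref{holder}, it also contributes $O(\eps^2N^2m_N^2)$. Therefore
\[
\sup_{J_0}E(v)\le\eps^5+C\eps^2N^2m_N^2\le\eps^5+9C\eps^6\le\tfrac12\eps^4 .
\]
This proves Proposition~\ref{almost}.

\subsection{Proof of Proposition~\ref{longtime}}\label{s:split}

We will write $\tilde u=b+r$, where $b$ is analytic and $r$ is bounded in the norm
\[
\|r\|_\cR:=\sup_Km_K^{-1}\|P_Kr\|_{\cX(\R)} .
\]

We first define the norm for $b$. Choose $\pi\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. For integers $k\ge0$, let $\Pi_k$ be the multiplier in time with symbol $\pi(\sqrt{|\tau|}-k)$. Its kernel is $O(\la k\ra(1+\la k\ra|t|)^{-10})$. Set $\|\cdot\|_{Y_k}:=\|\cdot\|_{Y_k'}+\|\cdot\|_{Y_k''}$, where
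\begin{align*}
\|w\|_{Y_k'}&:=\sup_{1\le|I|\le e^k}(e^k/|I|)^\gamma\|w\|_{X(I)},\\
\|w\|_{Y_k''}&:=e^{(\frac18-2\delta)k}\Bigl(\|w\|_\cA+\sup_{|I|=e^k}\|w\|_{L^4_{t,x}(I)}\Bigr)+1_{k\ge10}\,e^{-\delta k}\|w\|_{L^\infty_tL^2_x}.
\end{align*}
Let $\|g\|_{M_k}$ be defined like $\|g\|_{Y_k'}$, with $L^2_{t,x}(I)$ in place of $X(I)$.

If $b$ extends holomorphically in $x$ to the tube $|\operatorname{Im}x|<\delta$, write $b_y(t,x)=b(t,x+iy)$ and
\[
\|b\|_Y:=\sup_{|y|<\delta}\ \sup_{k\ge0}\ e^{-\beta k}\|\Pi_kb_y\|_{Y_k}.
\]
The map $b\mapsto b_y$ is the multiplier $e^{-y\cdot\xi}$, and $F(b)_y=b_y^2\,\overline{b_{-y}}$. Summing in $k$ gives $\|b_y\|_\cA\lesssim\|b\|_Y$. Cutting the annulus $|\xi|\sim K$ into finitely many sectors and choosing $y$ opposite to each, we obtain, for some $c_1>0$,
\begin{equation}\label{analytic}
\|b\|_\cA\lesssim\|b\|_Y,\qquad\|P_Kb\|_\cA\lesssim e^{-c_1K}\|b\|_Y .
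\end{equation}

\begin{lemma}\label{trilinear}
For $k\ge0$ and $|y|<\delta$ we can write $\Pi_k[F(b)_y]=\Pi_k\sum_ia_ig_i$ with
\begin{equation}\label{tri1}
\sum_i\|a_i\|_\cA\|g_i\|_{M_k}\lesssim e^{\beta k}\|b\|_Y^3 .
\end{equation}
If $k\ge30$ and $1\le|J|\le e^k$, then also
\begin{equation}\label{tri2}
\|\Pi_kF(b)\|_{L^1_xL^2_t(J)}\lesssim|J|^{1/2}e^{(\beta+\delta)k}\|b\|_Y^3 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\|b\|_Y=1$. Expand $F(b)_y$ into products $w_1w_2w_3$, where $w_i$ is $\Pi_{k_i}b_{\pm y}$ or its conjugate and $k_1\ge k_2\ge k_3$. Put $\nu=(k_1^2+k_2^2+k_3^2)^{1/2}$. Because time frequencies add, $\Pi_k$ annihilates the product unless
\[
k\le\nu+3\qquad\text{and}\qquad|k-k_1|\le2k_2+3 .
\]
For given $k$ and $k_2$ there are $O(\la k_2\ra^2)$ such products. We take $a=w_3$ and $g=w_1w_2$. Then \eqref{tri1} follows if, for some $c>0$ and all $1\le|I|\le e^k$,
\begin{equation}\label{goal}
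Q:=e^{-\beta k}(e^k/|I|)^\gamma\|w_1w_2\|_{L^2_{t,x}(I)}\|w_3\|_\cA\lesssim e^{-ck_2}.
\end{equation}
We use the elementary inequalities
\begin{align*}
\nu-k_1&\le0.42(k_2+k_3),\\
\nu-k_1&\le0.24(k_2+k_3)&&\text{if }k_2\le k_1/2,\\
\nu&\le\tfrac34(k_1+k_2)+\tfrac14k_3-0.006k_1&&\text{if }k_2\ge k_1/2 .
\end{align*}
By convexity and homogeneity, it is enough to check them at $(1,0,0)$, $(1,\frac12,0)$, $(1,\frac12,\frac12)$, $(1,1,0)$, and $(1,1,1)$. At these points $\nu$ is at most $1$, $1.1181$, $1.2248$, $1.4143$, and $1.7321$, respectively.

Let $\kappa=\frac18-2\beta=0.1248$, so that $\|w_i\|_\cA\le e^{-\kappa k_i}$. If $|I|\le e^{k_1}$, we put $w_1$ in $X(I)$ and $w_2$ in $\cA$. This gives
\[
Q\le e^{(\gamma-\beta)(k-k_1)-\kappa(k_2+k_3)}\lesssim e^{(0.105-\kappa)(k_2+k_3)}.
\]
If $|I|>e^{k_1}$ and $k_2\le k_1/2$, we do the same on subintervals of length $e^{k_1}$ and square sum:
\[
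Q\lesssim e^{\frac12(k-k_1)-\kappa(k_2+k_3)}\lesssim e^{(0.12-\kappa)(k_2+k_3)}.
\]
If $|I|>e^{k_1}$ and $k_2\ge k_1/2$, we use $\|w_i\|_{L^4_{t,x}(I)}\lesssim(|I|e^{-k_i})^{1/4}e^{-\kappa k_i}$ for $i=1,2$:
\[
Q\lesssim e^{\frac k2-(\frac14+\kappa)(k_1+k_2)-\kappa k_3}\lesssim e^{(6\beta-0.003)k_1}.
\]
This proves \eqref{goal}.

For \eqref{tri2}, normalize $f=(w_3)_J^*/\|w_3\|_\cA$. On the set where $f>|J|^{-1/2}$, the $L^2$-norm of $f$ is $O(|J|^{1/2})$ by \eqref{levels}. On the complement, \eqref{levels} and the definition of $\cA$ give $\|f\,(w_2)_J^*\|_2\lesssim\|w_2\|_\cA$. Hence
\[
\|w_1w_2w_3\|_{L^1_xL^2_t(J)}\lesssim|J|^{\frac12}\|w_3\|_\cA\bigl(\|w_1w_2\|_{L^2_{t,x}(J)}+\|w_1\|_{L^\infty_tL^2_x}\|w_2\|_\cA\bigr).
\]
The first term is covered by \eqref{goal}. In the second we have $k_1\ge10$, so
\[
\|w_1\|_{L^\infty_tL^2_x}\|w_2\|_\cA\le e^{(\beta+\delta)k_1-\kappa k_2}\lesssim e^{(\beta+\delta)k-ck_2}.
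\]
Summing gives \eqref{tri2}.
\end{proof}

Next we separate the paraboloid from the elliptic region. Let $K_j=4(1+\delta)^j$. Choose a smooth radial partition of unity $1=\sum_{j\ge0}q_j(\xi)$, with $q_0$ supported in $|\xi|\le K_1$ and $q_j=q(|\xi|/K_j)$ supported in $K_{j-1}\le|\xi|\le K_{j+1}$ for $j\ge1$. For $j\ge1$, let $\theta_j=\theta(\tau/K_j^2)$ be a bump equal to $1$ on $[K_{j-2}^2,K_{j+2}^2]$ and supported in $[K_{j-3}^2,K_{j+3}^2]$. Let $\theta_0$ be a bump equal to $1$ for $|\tau|\le K_2^2$ and supported in $|\tau|\le K_3^2$. Let $Q_j$, $\Theta_j$, and $\cE_j$ be the multipliers with symbols
\[
q_j(\xi),\qquad\theta_j(\tau),\qquad\frac{(1-\theta_j(\tau))q_j(\xi)}{\tau-|\xi|^2},
\]
and let $\cE=\sum_j\cE_j$. We have $(i\partial_t+\Delta)\tilde u=F(\tilde u)+e$, where $e$ consists of the Dirac masses in time $iu(0)$ at $t=0$ and $-iu(T)$ at $t=T$. Thus
\begin{equation}\label{identity}
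\tilde u=\sum_j\Theta_jQ_j\tilde u+\cE\bigl(F(\tilde u)+e\bigr).
\end{equation}

Call $j$ \emph{low} if $K_j\le100$, and \emph{high} otherwise. For high $j$, let $\Phi_j$ be a smooth spacetime multiplier, a parabolic rescaling of a fixed one, that equals $1$ on the support of $\theta_jq_j$ and is supported where $\sqrt\tau,|\xi|\in[K_{j-4},K_{j+4}]$. Say that $k$ is \emph{attached} to $j$ if $\Pi_k\Phi_j\ne0$. Then $k\ge30$ and $k=(1+O(\delta))K_j+O(1)$, and each $k$ is attached to $O(1)$ values of $j$. Let $D_j$ be the largest dyadic number that is at most $e^k$ for all attached $k$. Thus
\begin{equation}\label{Dj}
e^{(1-O(\delta))k}\lesssim D_j\le e^k\quad\text{for $k$ attached to $j$}.
\end{equation}
We write $\Gamma^j$ for the operators \eqref{gamma} with $P=Q_j$, and we take $K=K_j$ in $[\,\cdot\,]_I$.

\begin{lemma}\label{linear}
Let $j$ be high and let $k$ be attached to $j$.

\noindent{\rm(i)} Partition $\R$ into intervals $I$ of length $D\in[1,e^k]$. Suppose that $[w]_I\le B(De^{-k})^\gamma$ for all $I$, and that $\sum_{I\cap J\neq\emptyset}[w]_I^2\le B^2$ whenever $|J|=e^k$. Then $\|\Pi_kw\|_{Y_k''}\lesssim k^3e^{-\delta k}B$.

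\noindent{\rm(ii)} We have $\|\Pi_k\Gamma^j_{\le D_j}(ag)\|_{Y_k}\lesssim\|a\|_\cA\|g\|_{M_k}$. The same bound holds for $\Pi_k\cE(ag)$, for every $k\ge0$.
\end{lemma}

\begin{proof}
(i) The $L^\infty_tL^2_x$ bound is immediate. For $|J|=e^k$,
\[
\|w\|_{L^4_{t,x}(J)}^4\lesssim k^8D^{-\frac12+4\delta}(De^{-k})^{2\gamma}B^4\le k^8e^{-(\frac12-4\delta)k}B^4 .
\]
By the kernel bound for $\Pi_k$, this also controls $\|(\Pi_kw)_J^*\|_4$ for $|J|\le e^k$, at the cost of a factor $k$. For $|J|\ge e^k$ we square sum over $I$:
\[
|J|^{-\frac12}\|w_J^*\|_2\lesssim k^2D^{-\frac18+\delta}(De^{-k})^\gamma B\le k^2e^{-(\frac18-\delta)k}B .
\]
These estimates give (i).

(ii) Let $\|a\|_\cA=\|g\|_{M_k}=1$. The derivatives $\partial_\tau^l\partial_\xi^\alpha$ of the symbol of $\cE$ are $O((1+|\tau|^{1/2}+|\xi|)^{-2-2l-|\alpha|})$. So the kernel of $\Pi_k\cE$ is bounded by a multiple of
\[
\la k\ra(1+\la k\ra|t|)^{-10}\,|x|^{-1}\la x\ra^{-10}.
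\]
Convolution with the spatial factor maps $L^{4/3}$ to $L^2\cap L^4$. Since $\|ag(t)\|_{4/3}\le\|g(t)\|_2$, this gives the $Y_k'$ bound for $w=\Pi_k\cE(ag)$. For unit intervals $I$ it also gives
\[
\|w_I^*\|_{L^2\cap L^4}\lesssim\la k\ra^C\sum_{n\in\mathbb Z}\la n\ra^{-10}\|g\|_{L^2_{t,x}(I+n)} .
\]
The norms of $g$ on unit intervals are at most $e^{-\gamma k}$, and their squares sum to $O(1)$ over any time span $e^k$. Hence each of the three norms occurring in $Y_k''$ is $O(\la k\ra^Ce^{-\gamma k/2})$, which suffices. The same argument bounds $\Pi_k\Gamma^j_{\le8}(ag)$ in $Y_k''$, since $\Pi_k\Gamma^j_{\le8}$ has kernel $O(k^C\la t\ra^{-10}\la x\ra^{-10})$.

For $8<D\le D_j$, Lemma~\ref{dispersed}(ii) shows that (i) applies to $\Gamma^j_D(ag)$, with intervals of length $D/8$ and $B\lesssim1$. There are $O(k)$ such $D$, so the $Y_k''$ bound follows.

In $Y_k'$ we cannot afford a power of $k$. Let $1\le|I|\le e^k$, and let $D'$ be the smaller of $D_j$ and the least dyadic number exceeding $8|I|$. We apply \eqref{w2} to $\Gamma^j_{\le D'}$, which sees $g$ only within distance $O(|I|)$ of $I$, and Lemma~\ref{dispersed}(ii) to the rest. Since $\gamma<\frac14$,
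\[
\|\Gamma^j_{\le D_j}(ag)\|_{X(I)}\lesssim(|I|e^{-k})^\gamma+\sum_{D'<D\le D_j}\Bigl(\frac{|I|}D\Bigr)^{\frac14}(De^{-k})^\gamma\lesssim(|I|e^{-k})^\gamma .\qedhere
\]
\end{proof}

We can now improve any given splitting of $\tilde u$.

\begin{lemma}\label{improve}
Under the hypotheses of Proposition~\ref{longtime}, suppose $\tilde u=b+r$ with $\|b\|_Y\le\eta^{1/3}$ and $\|r\|_\cR<\infty$. Then $\tilde u=b'+r'$ with
\[
\|b'\|_Y\lesssim\eta,\qquad\|r'\|_\cR\lesssim1+\eta^{2/3}\|r\|_\cR .
\]
\end{lemma}

\begin{proof}
Write $A=1+\eta^{2/3}\|r\|_\cR$ and $R=F(\tilde u)-F(b)$. Let $m_{(j)}=m_K$ for a dyadic $K\sim K_j$.

\emph{Step 1: the terms containing $r$.} We claim that
\begin{equation}\label{Rbound}
\|P_KR\|_{\cX'}\lesssim Am_K .
\end{equation}
Indeed, $R$ is a sum of monomials in $b$, $r$, and their conjugates, each containing $r$. Also $\|b\|_\cB+\|r\|_\cB\lesssim\eta^{1/3}$ and $\|r\|_\cX\lesssim m_1\|r\|_\cR$. For $K<16$ we apply \eqref{holder} directly. For $K\ge16$ we split each factor at frequency $K/16$, and only terms with a high-frequency factor survive. If that factor comes from $r$, we use $\|P_{>K/16}r\|_\cX\lesssim m_K\|r\|_\cR$. If it comes from $b$, we put a factor $r$ in $\cX$ and gain $e^{-cK}$ from \eqref{analytic}. As $e^{-cK}m_1\lesssim m_K$, the claim follows.

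The kernel of $\cE_j$ is $O(K_j^3\la K_j^2t\ra^{-2}\la K_jx\ra^{-4})$. To see this, rescale and subtract $q(|\xi|)/(\tau+i)$ from the symbol; the case $j=0$ is the same. By Young's inequality, $\cE_j$ and its adjoint map $L^2_tL^{4/3}_x+L^{8/5}_tL^{4/3}_x$ to $L^2_tL^4_x\cap L^{8/3}_tL^4_x$, uniformly in $j$. By duality, $\cE_j$ maps $\cX'$ to $\cX$. The kernel bound also gives $\|\cE_je\|_\cX\lesssim m_{(j)}$, because $\|P_Ku(t)\|_4\lesssim K^{3/4}m_K$ for all $K\ge1$ and $t\in[0,T]$. Together with \eqref{w2} and \eqref{Rbound}, we obtain
\begin{equation}\label{rparts}
\|\cE_j(R+e)\|_\cX\lesssim Am_{(j)},\qquad\|\Gamma^j_{\le D}R\|_\cX\lesssim Am_{(j)},
\end{equation}
the first for all $j$, and the second for high $j$ and $D\le D_j^3$.

\emph{Step 2: the distant past.} Fix a high $j$ and let
\[
Z_j:=\Theta_j\bigl[Q_j\tilde u-\Gamma^j_{\le D_j}F(\tilde u)\bigr]=\Theta_j\Bigl[\rho_j+\sum_{D>D_j}\Gamma^j_DF(\tilde u)\Bigr],
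\]
where $\rho_j=1_{t\ge0}e^{it\Delta}Q_ju(0)-1_{t\ge T}e^{i(t-T)\Delta}Q_ju(T)$. The function $Q_j\tilde u-\rho_j$ is the full retarded Duhamel integral of $Q_jF(\tilde u)$. Therefore
\[
\sum_{D>D_j}\Gamma^j_DF(\tilde u)(t)=-\frac1{D_j}\int_{s<t}\varphi'\Bigl(\frac{t-s}{D_j}\Bigr)e^{i(t-s)\Delta}\bigl[Q_j\tilde u-\rho_j\bigr](s)\,ds .
\]
So on every interval of length $D_j$, the function $|Z_j|$ is bounded by an average of moduli of free waves of frequency $\sim K_j$ and $L^2$-norm $O(\eta)$.

Write $Z_j=Z_j^b+Z_j^r$, where
\begin{align*}
Z_j^r&:=\Theta_j\Bigl[\rho_j1_{|\rho_j|>\eta/D_j}+\sum_{D_j<D\le D_j^3}\Gamma^j_DR\Bigr],\\
Z_j^b&:=\Theta_j\Bigl[\rho_j1_{|\rho_j|\le\eta/D_j}+\sum_{D_j<D\le D_j^3}\Gamma^j_DF(b)+\sum_{D>D_j^3}\Gamma^j_DF(\tilde u)\Bigr].
\end{align*}
At each time the set $\{|\rho_j|>\eta/D_j\}$ has measure $O(D_j^2)$. A weight of norm one in $\cA$, restricted to this set, thus has $L^\infty_tL^2_x$-norm $O(D_j^{1/2})$, and \eqref{w3} applies to it. Weights in $L^8_tL^4_x$ are handled by Strichartz. With \eqref{rparts}, this gives
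\begin{equation}\label{Zr}
\|Z_j^r\|_\cX\lesssim Am_{(j)} .
\end{equation}

We next show that, whenever $|I|=D_j$,
\begin{equation}\label{Zb}
\|Z_j^b\|_{L^\infty_xL^2_t(I)}\lesssim\eta D_j^{-\frac12+\beta+O(\delta)} .
\end{equation}
This is clear for the first term of $Z_j^b$. For the second, apply Lemma~\ref{kernel} and split the relevant times into $O(D/D_j)$ intervals of length $D_j$. By \eqref{tri2} and \eqref{Dj}, each of the $O(K_j)$ values of $D$ contributes
\[
\lesssim D_j^{-1}\sum_{k\text{ attached}}\ \sup_{|J|=D_j}\|\Pi_kF(b)\|_{L^1_xL^2_t(J)}\lesssim\eta D_j^{-\frac12+\beta+O(\delta)} .
\]
For the third, note that $Q_jF(\tilde u)=Q_j[F(\tilde u)-F(P_1\tilde u)]$. For $|J|\ge1$ its $L^1_{t,x}(J)$-norm is
\[
\lesssim\|\tilde u\|_{L^2_tL^4_x(J)}^2\|P_{>1}\tilde u\|_{L^\infty_tL^2_x}\lesssim\eta^3|J| .
\]
The dispersive estimate then gives $\|\Gamma^j_DF(\tilde u)\|_{L^\infty_{t,x}}\lesssim\eta^3D^{-1/2}$. So the third term contributes $O(\eta^3D_j^{-1})$, and \eqref{Zb} is proved.

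We have an $L^2$ bound for the free waves in $Z_j$, but not for those in $Z_j^b$. To use both pieces of information, let
\[
\Omega_j:=\{(t,x):|Z_j|\le2|Z_j^b|\}.
\]
Off $\Omega_j$ we have $|Z_j|\le2|Z_j^r|$, so $1_{\Omega_j^c}Z_j$ obeys \eqref{Zr}. On the other hand, $|1_{\Omega_j}Z_j|$ is dominated both by $|Z_j|$ and by $2|Z_j^b|$. Lemma~\ref{dispersed}(i) therefore yields
\[
[1_{\Omega_j}Z_j]_I\lesssim\eta D_j^{\frac\beta2+O(\delta)}\quad\text{for }|I|=D_j .
\]
By \eqref{Dj}, the definition of $[\,\cdot\,]_I$, and Lemma~\ref{linear}(i), the $Y_k$-norm of $\Pi_k(1_{\Omega_j}Z_j)$ is $O(\eta e^{(\beta/2+O(\delta))k})$ for attached $k$. For $|y|<\delta$, the operator $w\mapsto(\Phi_jw)_y$ has a kernel of $L^1$-norm $O(e^{O(\delta)k})$. Since $\delta$ is small compared with $\beta$, we conclude that
\begin{equation}\label{far}
\Bigl\|\sum_{j\text{ high}}\Phi_j(1_{\Omega_j}Z_j)\Bigr\|_Y\lesssim\eta .
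\end{equation}

\emph{Step 3: the new splitting.} Let $b^0:=\sum_{j\text{ low}}\Theta_jQ_j\tilde u$. It has bounded spacetime frequency, and $\Pi_k\Theta_0=0$ for $k\ge10$. So the hypotheses and Bernstein give $\|b^0\|_Y\lesssim\eta$. Define
\begin{align*}
b'&:=b^0+\cE F(b)+\sum_{j\text{ high}}\bigl[\Theta_j\Gamma^j_{\le D_j}F(b)+\Phi_j(1_{\Omega_j}Z_j)\bigr],\\
r'&:=\cE(R+e)+\sum_{j\text{ high}}\bigl[\Theta_j\Gamma^j_{\le D_j}R+\Phi_j(1_{\Omega_j^c}Z_j)\bigr].
\end{align*}
Since $\Phi_jZ_j=Z_j$, \eqref{identity} shows that $\tilde u=b'+r'$. By \eqref{tri1}, Lemma~\ref{linear}(ii), and \eqref{far}, we have $\|b'\|_Y\lesssim\eta+\|b\|_Y^3\lesssim\eta$. Only $O(1)$ values of $j$ contribute to each $P_Kr'$, so \eqref{rparts} and \eqref{Zr} give $\|r'\|_\cR\lesssim A$.
\end{proof}

To finish, start from $b=b^0$ and $r=\tilde u-b^0$. Here $\|r\|_\cR$ is finite, because $u$ is smooth, $\tilde u$ has compact support in time, and $m_K\ge\eta K^{-2}$. If $\eta_0$ is small, Lemma~\ref{improve} can be iterated. Each step keeps $\|b\|_Y\le C\eta\le\eta^{1/3}$ and replaces $\|r\|_\cR$ by at most $C+\frac12\|r\|_\cR$. After finitely many steps we have $\|r\|_\cR\le3C$. By \eqref{holder} and \eqref{analytic},
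\[
\|P_Ku\|_{\cX([0,T])}\lesssim\|P_Kr\|_\cX+T^{1/2}\|P_Kb\|_{L^\infty_tL^4_x}\lesssim m_K+\eta e^{-c_1K}T^{1/2}.
\]
This proves Proposition~\ref{longtime}, and with it Theorem~\ref{main}. \qed

\end{document}
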